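\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qu}[thm]{\textbf{Question}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{On Betti numbers of congruence covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a finite complex with an integral representation of its fundamental group, and let $X_N$ be the congruence cover of level $N$. We determine, up to an explicit positive factor, which functions of $N$ occur as the dimension of the new cohomology of $X_N$: they are the nullities of sequences of integer matrices computable in space $O(\log N)$. Each of them is realized, with no error term, by the first cohomology of a closed hyperbolic $3$-manifold. This characterizes exactly the sets of levels at which cohomology can appear. Our second result is that no algorithm decides, given a closed hyperbolic $3$-manifold and a surjection of its fundamental group onto $\SL_{30}(\Z)$, whether all the congruence covers are rational homology spheres. The same holds for the $p$-adic analytic tower at any prime $p$.
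\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\subsection{Abelian case}

Let $X$ be a finite connected CW complex and $\rho:\pi_1(X)\to \GL_n(\Z)$ a homomorphism. The \emph{congruence cover} $X_N$ of level $N\ge1$ is the connected cover attached to the kernel of $\rho$ modulo $N$. Our subject is the dependence of the Betti numbers $b_j(X_N)=\dim H^j(X_N,\C)$ on $N$. The basic example is a surjection $\pi_1(X)\to\Z^m$, with $\Z^m$ viewed as a group of unipotent matrices, so that $X_N\to X$ has group $(\Z/N)^m$.

\begin{thm}[Sarnak--Adams \cite{SA}]\label{t:SA}
In this example $b_j(X_N)$ is polynomial periodic: on each residue class modulo a suitable integer it is a polynomial in $N$.
\end{thm}

The reason is as follows. The cohomology of $X_N$ is the sum of the twisted cohomology groups of $X$ over the $N$-torsion points of the torus $\Hom(\Z^m,\C^\times)$. Twisted cohomology jumps along algebraic subvarieties, and by Laurent's theorem \cite{Lau} the torsion points of a subvariety are those of finitely many cosets of subtori. Hironaka \cite{Hir} proved an analogue for branched abelian covers of algebraic surfaces.

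Sarnak and Adams also began the study of non-abelian congruence covers (\cite{SA}, \cite{Ada}). There the finite representations no longer lie in a single algebraic family, and the general theorems in the literature are of an asymptotic kind. They concern the tower $N=p^k$. If the $p$-adic closure of the image of $\rho$ has dimension $D$, then $b_j(X_{p^k})$ is a constant times the degree of the cover, up to an error $O(p^{k(D-1)})$. This is due to Calegari--Emerton \cite{CE} and Bergeron--Linnell--L\"uck--Sauer \cite{BLLS}, building on Harris \cite{Har}. Kionke \cite{Kio} showed that the same numbers converge $p$-adically. In certain towers of hyperbolic $3$-manifolds one even has $b_1(X_{p^k})=0$ for all $k$, by Calegari--Dunfield \cite{CD} and Boston--Ellenberg \cite{BE}. These results leave two questions open.

\begin{qu}\label{q:describe}
What replaces Theorem \ref{t:SA} for general $\rho$? In particular, at which sets of levels can cohomology appear?
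\end{qu}

\begin{qu}\label{q:decide}
Can one decide whether a given congruence tower of hyperbolic $3$-manifolds consists of rational homology spheres?
\end{qu}

We answer both. The answer to the first is phrased in terms of a class of functions which we now introduce.

\subsection{Nullity functions}

Write $b_j^{\new}(X_N)$ for the dimension of the quotient of $H^j(X_N,\C)$ by the classes pulled back from the covers $X_{N'}$, where $N'$ runs over the proper divisors of $N$.

\begin{defn}\label{d:nullity}
A \textbf{logspace family} consists of integers $s,s'\ge0$ and, for each $N\ge2$, a matrix $A_N$ with rows indexed by $(\Z/N)^s$ and columns indexed by $(\Z/N)^{s'}$, such that
\begin{itemize}
\item all entries lie in a finite set of integers independent of $N$;
\item some deterministic Turing machine computes $A_N(i,j)$ from the binary expansions of $N,i,j$ using $O(\log N)$ tape cells.
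\end{itemize}
A \textbf{nullity function} is a function on $\Z_{\ge2}$ of the form $\nu(N)=\dim\ker A_N$ for a logspace family. Its \textbf{support} is $\{N:\nu(N)>0\}$.
\end{defn}

Diagonal matrices show that every function $\Z_{\ge2}\to\Z_{\ge0}$ which is bounded by a power of $N$ and computable in space $O(\log N)$ is a nullity function. Examples are the number of solutions modulo $N$ of a system of polynomial equations, and the characteristic functions of the twin primes, the Mersenne primes or the Wieferich primes. On the other hand a nullity function is computable in time polynomial in $N$, so not every decidable set is a support. See \cite{ABO} for the place of such rank conditions in complexity theory.

\subsection{Main results}\label{sub:main}

Our first theorem identifies the new Betti numbers of congruence covers with the nullity functions, up to a weight. Here $\varphi$ is Euler's function.

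\begin{thm}[Proposition \ref{p:upper}, Theorem \ref{t:realize}]\label{t:intro-main}\leavevmode
\begin{enumerate}[(i)]
\item For all $X$, $\rho$ and $j$, both $N\mapsto b_j(X_N)$ and $N\mapsto b_j^{\new}(X_N)$ are nullity functions.
\item Let $\nu$ be a nullity function. There exist $r\ge1$, a closed hyperbolic $3$-manifold $M$ and a homomorphism $\rho:\pi_1(M)\to\SL_{5r}(\Z)$ such that for every $N\ge2$,
\[
b_1^{\new}(M_N)=\varphi(N)N^{3r}\nu(N),\qquad b_1(M_N)=\sum_{d\mid N,\ d>1}\varphi(d)\,d^{3r}\nu(d).
\]
\end{enumerate}
\end{thm}

For the groups used in (ii) some weight tending to infinity is unavoidable (Remark \ref{r:weight}). Since the weight is positive and there is no error term, the second half of Question \ref{q:describe} has an exact answer. A subset of $\Z_{\ge2}$ is of the form $\{N: b_j^{\new}(X_N)>0\}$ if and only if it is the support of a nullity function. At prime levels we can moreover take the image of $\rho$ to be a full special linear group.

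\begin{thm}[\S\ref{sub:SLn}]\label{t:intro-primes}
For a set $\mathcal P$ of primes the following are equivalent.
\begin{enumerate}[(i)]
\item $\mathcal P$ is the set of primes in the support of a nullity function.
\item $\mathcal P=\{p:b_j(X_p)>0\}$ for some $X$, $\rho$ and $j$.
\item $\mathcal P=\{p:b_1(M_p)>0\}$ for some closed hyperbolic $3$-manifold $M$ and some surjection $\rho:\pi_1(M)\to\SL_n(\Z)$.
\end{enumerate}
\end{thm}

Thus there is a hyperbolic $3$-manifold whose congruence cover with group $\SL_n(\F_p)$ has positive first Betti number exactly when $p+2$ is prime. No description by congruence conditions, or by Frobenius conditions in a number field, can therefore hold in general. The construction is effective, and this settles Question \ref{q:decide}.

\begin{thm}[\S\ref{sub:undecidable}]\label{t:intro-undecidable}
There is no algorithm which, given a triangulated closed hyperbolic $3$-manifold $M$ and a surjection $\rho:\pi_1(M)\to\SL_{30}(\Z)$, decides whether $b_1(M_N)=0$ for all $N$. The same is true if $N$ is restricted to the primes, or to the powers of any fixed prime.
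\end{thm}

We stress that $\rho$ has a large kernel in our examples. The theorems say nothing about the congruence covers of an arithmetic hyperbolic manifold defined by its own arithmetic structure.

Let us outline the proof of Theorem \ref{t:intro-main}.(ii). Surgery reduces it to a problem about a matrix over the group ring of an arithmetic group: we must prescribe its kernel in \emph{every} irreducible representation with finite image. A computation in space $O(\log N)$ can be carried out with finitely many counters modulo $N$. The Schr\"odinger representation of a Heisenberg group modulo $N$ is a natural model of such a counter, and translation adds one to it. What is missing is the test for zero. This is a projection of rank one, which no fixed element of the group ring provides for all $N$. We obtain it from property (T).

\begin{prop}[Proposition \ref{p:zero-test}]\label{p:intro-zero}
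Let $H\subset\SL_5(\Z)$ be the semidirect product of the $7$-dimensional integral Heisenberg group with $\SL_3(\Z)$. There is a finite system of linear equations over $\Q[H]$, with uniquely determined auxiliary unknowns, which defines the projection onto the delta function at the origin in each Schr\"odinger representation of $H$. In every other irreducible representation with finite image it defines the zero operator.
\end{prop}

The uniqueness of the auxiliary unknowns and the vanishing in all other representations are what remove the error term.

The idea of running a machine inside a group ring is due to Grabowski (\cite{Gra14}, \cite{Gra15}), following Austin \cite{Aus}. Grabowski used it to prescribe $L^2$-Betti numbers and to prove that their vanishing is undecidable. In those papers the projections come from the torsion elements of lamplighter-type groups, which do not embed in $\GL_n(\Z)$. Bridson and Wilton \cite{BW} proved undecidability results about the collection of all finite quotients of a finitely presented group. In Theorem \ref{t:intro-undecidable}, by contrast, the finite quotients are fixed in advance and the group is that of a hyperbolic $3$-manifold.

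\subsection{Organization}

Section \ref{s:definable} introduces definable operators and shows that their kernels are realized by hyperbolic $3$-manifolds. Section \ref{s:heisenberg} studies the group $H$ and constructs the test for zero. Section \ref{s:machines} uses it to simulate counter machines. The theorems above are deduced in Section \ref{s:betti}, which ends with some remaining questions.

\subsection{Notation and convention}

\begin{itemize}
\item A \emph{representation} is a finite-dimensional unitary complex representation with finite image.
\item A $k\times l$ matrix $A$ over $\Q[\Gamma]$ gives a map $A_V:V^l\to V^k$ for each representation $V$ of $\Gamma$. Its adjoint is given by the matrix $A^*$, obtained by transposing and inverting the group elements.
\item For $\Gamma\subset\GL_n(\Z)$, the kernel of reduction modulo $N$ on $\Gamma$ is $\Gamma(N)$.
\item A finitely generated group is \emph{FAb} if all its subgroups of finite index have finite abelianization. The groups $\SL_n(\Z)$ and $\Z^n\rtimes\SL_n(\Z)$ with $n\ge3$ are finitely presented and have property (T) (\cite[\S1.7]{BHV}), so they are FAb.
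\item All $3$-manifolds are connected and oriented.
\end{itemize}

\section{Definable operators}\label{s:definable}

In this section $\Gamma$ is an arbitrary group. We enlarge $\Q[\Gamma]$ without enlarging the supply of kernels, and then pass from kernels to cohomology.

\subsection{Operators defined by linear systems}

The next definition is a form of Cohn's rational closure (\cite[Ch.~7]{Coh}).

\begin{defn}
Let $T$ be a family of linear maps $T_V:V^l\to V^k$, one for each representation $V$ of $\Gamma$. We call $T$ \textbf{definable} if there is a matrix $A$ over $\Q[\Gamma]$ with $l+k+m$ columns, for some $m\ge0$, such that for every $V$ the projection
\[
\ker A_V\longrightarrow V^l\times V^k
\]
is injective with image the graph of $T_V$. We call $T$ \textbf{bounded} if $\sup_V\|T_V\|<\infty$.
\end{defn}

The three groups of unknowns are the input, the output and the auxiliary unknowns. A $\Gamma$-map $V\to V'$ carries solutions to solutions. Hence a definable operator commutes with $\Gamma$-maps, and is determined by its values on irreducible representations. A definable operator for a subgroup of $\Gamma$ gives one for $\Gamma$, by restriction of representations.

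\begin{lem}\label{l:closure}\leavevmode
\begin{enumerate}[(i)]
\item Matrices over $\Q[\Gamma]$ are definable. Sums, composites and block matrices of definable operators are definable, and so are their entries.
\item If $T$ is definable and every $T_V$ is invertible, then $T^{-1}$ is definable.
\item If $T$ is definable, there is a matrix $A$ over $\Z[\Gamma]$ with $\dim\ker A_V=\dim\ker T_V$ for all $V$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), write the defining systems side by side and treat the intermediate values as further auxiliary unknowns. These are determined by the input. For (ii), exchange input and output. For (iii), add the equations saying that the output is zero and clear denominators.
\end{proof}

\begin{lem}\label{l:projection}
Let $L\subset\Gamma$ be a finitely presented FAb subgroup. Then $H^1(L,V)=0$ for every representation $V$ of $L$, and the orthogonal projection $E_L:V\to V^L$ is definable.
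\end{lem}

\begin{rem}
For any finitely generated $L$ one can express the relation $w=E_Lv$ by linear equations. The hypothesis is needed to make the auxiliary unknowns unique.
\end{rem}

\begin{proof}
Let $L_1$ be the kernel of the action on $V$. It has finite index, so $H^1(L,V)$ injects into $H^1(L_1,V)=\Hom(L_1,V)=0$.

A presentation of $L$ with $a$ generators and $b$ relators gives a complex
\[
V\xrightarrow{\partial_0}V^a\xrightarrow{\partial_1}V^b
\]
of matrices over $\Z[L]$, with $\ker\partial_0=V^L$ and $\ker\partial_1/\im\partial_0=H^1(L,V)=0$. Hence the Laplacian $\Delta=\partial_0\partial_0^*+\partial_1^*\partial_1$ is invertible on $V^a$ for every $V$. We claim that
\[
E_L=1-\partial_0^*\Delta^{-1}\partial_0.
\]
The right side is the identity on $V^L$. A vector orthogonal to $V^L$ can be written as $v=\partial_0^*u$ with $u\in\im\partial_0$. Then $\partial_0v=\Delta u$, so the right side kills $v$. This proves the claim, and Lemma \ref{l:closure} applies.
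\end{proof}

\subsection{From kernels to hyperbolic manifolds}

\begin{lem}\label{l:group}
Suppose that $\Gamma$ is finitely presented and FAb, and let $A$ be a $k\times l$ matrix over $\Z[\Gamma]$. There is a finitely presented group $\Pi$ with a surjection $\Pi\to\Gamma$ such that $H^1(\Pi,V)\simeq\ker A_V$ for every representation $V$ of $\Gamma$.
\end{lem}

\begin{proof}
Write $A_{ij}=\sum_\gamma a_{ij}(\gamma)\gamma$. Let $\Pi$ be the quotient of the free product of $\Gamma$ with the free group on $\tau_1,\dots,\tau_l$ by the relators
\[
R_i=\prod_{j,\gamma}(\gamma\tau_j\gamma^{-1})^{a_{ij}(\gamma)},\qquad 1\le i\le k,
\]
with the factors taken in any order. Map $\Pi$ to $\Gamma$ by sending each $\tau_j$ to $1$. A $1$-cocycle $c$ on the free product is the same as a cocycle on $\Gamma$ together with arbitrary vectors $v_j=c(\tau_j)$. On elements $\kappa$ acting trivially, $c$ is additive and satisfies
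\begin{equation}\label{e:conj}
c(\gamma\kappa\gamma^{-1})=\gamma\, c(\kappa).
\end{equation}
So $c(R_i)=(Av)_i$, and $Z^1(\Pi,V)=Z^1(\Gamma,V)\oplus\ker A_V$. The coboundaries form the first summand, since $H^1(\Gamma,V)=0$.
\end{proof}

\begin{prop}\label{p:surgery}
Let $\Pi$ be a finitely presented group. There is a closed hyperbolic $3$-manifold $M$ with a surjection $\pi_1(M)\to\Pi$ which induces an isomorphism $H^1(\Pi,V)\simeq H^1(M,V)$ for every representation $V$ of $\Pi$. Such a manifold and surjection can be computed from a presentation of $\Pi$.
\end{prop}

\begin{rem}
Surgery on a hyperbolic link is a familiar way to control the homology of covers; see the result of Kawauchi used in \cite[\S1]{CM}. The point here is that one surgery coefficient works for all $V$.
\end{rem}

\begin{proof}
Choose a presentation with $a\ge1$ generators and $b\ge1$ relators. Let $Y$ be the connected sum of $a$ copies of $S^1\times S^2$, so that $\pi_1(Y)$ is the free group on the generators. Let $K\subset Y$ be a link whose $b$ components represent the conjugacy classes of the relators, and let $Y_K$ be its exterior. On the $i$-th boundary torus take a meridian $\mu_i$ and a longitude $\lambda_i$ forming a positively oriented basis, joined to the base point by a common path. The kernel of $\pi_1(Y_K)\to\pi_1(Y)$ is normally generated by the $\mu_i$. The kernel of $\pi_1(Y_K)\to\Pi$ is normally generated by the $\mu_i$ and the $\lambda_i$. For $h\ge1$ let $M(K,h)$ be the Dehn filling which kills every $\mu_i^h\lambda_i$. Its fundamental group surjects onto $\Pi$.

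Lift the free generators to $\xi_1,\dots,\xi_a\in\pi_1(Y_K)$ and write
\begin{equation}\label{e:longitude}
\lambda_i=w_i\kappa_i,
\end{equation}
where $w_i$ is a word in the $\xi_k$ and $\kappa_i$ is a product of conjugates of the $\mu_j^{\pm1}$. Let $C$ be the total number of such conjugates in $\kappa_1,\dots,\kappa_b$. We claim that $M(K,h)$ has the required cohomology whenever $h>C$.

Let $c$ be a cocycle on $\pi_1(M(K,h))$ with values in $V$, regarded as a cocycle on $\pi_1(Y_K)$. Put $u=(c(\mu_i))_i\in V^b$. The boundary tori act trivially on $V$, so $(c(\lambda_i))_i=-hu$. Let $c'$ be the cocycle inflated from the free group $\pi_1(Y)$ with $c'(\xi_k)=c(\xi_k)$ for all $k$. Then $c'(\mu_i)=0$. The cup product of $c$ and $c'$, formed with the inner product of $V$, is a class in $H^2(Y_K,\C)$. It vanishes on the null-homologous cycle $\partial Y_K$, which means that
\begin{equation}\label{e:cup}
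\sum_i\langle c(\mu_i),c'(\lambda_i)\rangle=0.
\end{equation}
The cocycle $c-c'$ vanishes on the words $w_i$. By \eqref{e:conj} and \eqref{e:longitude} we get $((c-c')(\lambda_i))_i=\Lambda u$, where $\Lambda$ is a matrix over $\Z[\Pi]$ whose entries contain $C$ signed group elements in all. In particular $\|\Lambda_V\|\le C$. Now \eqref{e:cup} gives
\[
-h\|u\|^2=\langle u,\Lambda u\rangle,
\]
so $u=0$ if $h>C$. Then $c$ vanishes on all the $\mu_i$ and $\lambda_i$, hence on their normal closure, and $c$ is inflated from $\Pi$. Inflation is always injective in degree one, so the claim follows.

By Myers \cite[Thm 1.1]{Mye} and Thurston's hyperbolization theorem, every nonempty link in a closed $3$-manifold is homotopic to one whose complement is hyperbolic of finite volume. For such a $K$, the manifold $M(K,h)$ is hyperbolic for all large $h$, by the hyperbolic Dehn surgery theorem (\cite{Thu}).

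Finally, one can enumerate all triples consisting of a link $K$ as above, expressions \eqref{e:longitude}, and an integer $h>C$. Whether a triangulated closed $3$-manifold is hyperbolic is decidable (\cite{Man}, \cite{Kup}). We take the first hyperbolic $M(K,h)$ in the enumeration.
\end{proof}

\begin{cor}\label{c:realize}
Let $\Gamma\subset\GL_n(\Z)$ be finitely presented and FAb, and let $T$ be a definable operator. There is a closed hyperbolic $3$-manifold $M$ with a surjection $\rho:\pi_1(M)\to\Gamma$ such that $\dim H^1(M,V)=\dim\ker T_V$ for every representation $V$ of $\Gamma$. In particular
\[
b_1(M_N)=\dim\ker T_{\C[\Gamma/\Gamma(N)]}=\sum_V\dim V\cdot\dim\ker T_V,
\]
where $V$ runs over the irreducible representations of $\Gamma/\Gamma(N)$. Those $V$ which are nontrivial on $\Gamma(N')$ for every proper divisor $N'$ of $N$ contribute $b_1^{\new}(M_N)$.
\end{cor}

\begin{proof}
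Combine Lemma \ref{l:closure}.(iii), Lemma \ref{l:group} and Proposition \ref{p:surgery}. The formula is Shapiro's lemma. The last assertion holds because the classes pulled back from $M_{N'}$ are the $\Gamma(N')$-invariant classes.
\end{proof}

\section{Schr\"odinger representations}\label{s:heisenberg}

We now describe the group which models a single counter and prove Proposition \ref{p:intro-zero}.

\subsection{The group $H$}

Let $H\subset\SL_5(\Z)$ be the group of block matrices
\[
\begin{pmatrix}1&a&c\\0&g&b\\0&0&1\end{pmatrix},\qquad g\in\SL_3(\Z),\quad a,b\in\Z^3,\quad c\in\Z,
\]
where $a$ is a row and $b$ is a column. Let $y_a$, $t_b$ and $z^c$ be the elements with $g=1$ in which only $a$, only $b$ or only $c$ may be nonzero. They generate the Heisenberg group, $z$ is central in $H$, and
\begin{equation}\label{e:commutator}
y_at_b=t_by_az^{ab}.
\end{equation}
Put $x:=t_{(1,0,0)}$. We will use the subgroups
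\[
L:=\{b=0,\ c=0\},\qquad L':=\{a=0,\ c=0\}.
\]
Both are isomorphic to $\Z^3\rtimes\SL_3(\Z)$. So the projections $E:=E_L$ and $E':=E_{L'}$ are definable by Lemma \ref{l:projection}.

\begin{lem}\label{l:FAb}
For every $r\ge1$ the group $H^r$ is finitely presented and FAb.
\end{lem}

\begin{proof}
Both properties pass to finite products, and $H$ is an extension of finitely presented groups. Let $H_1\subset H$ have finite index and let $f:H_1\to\C$ be a homomorphism. Then $f$ kills $H_1\cap L$ and $H_1\cap L'$. The elements $y_a$ and $t_b$ lying in $H_1$ generate a subgroup of finite index in the Heisenberg group, so $f$ kills the intersection of $H_1$ with the Heisenberg group. Thus $f$ factors through a subgroup of finite index in $\SL_3(\Z)$, and $f=0$.
\end{proof}

Let $\zeta$ be a root of unity of order $d$. On the subgroup $H_d=\{b\equiv0\bmod d\}$ the function $\zeta^c$ is a character. The \textbf{Schr\"odinger representation} $S_\zeta$ is the representation of $H$ induced from it. It has an orthonormal basis $\delta_v$, $v\in(\Z/d)^3$, on which
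\[
t_b\delta_v=\delta_{v+b},\qquad y_a\delta_v=\zeta^{av}\delta_v,\qquad g\delta_v=\delta_{gv},\qquad z\delta_v=\zeta\delta_v.
\]
The $\delta_v$ are eigenvectors of the $y_a$ with distinct characters, and they are permuted transitively by the $t_b$. So $S_\zeta$ is irreducible. It is trivial on $H(N)$ if and only if $d\mid N$. On $S_\zeta$ the operator $E$ is the projection onto $\C\delta_0$, and
\begin{equation}\label{e:EE}
E'\delta_v=d^{-3}\sum_w\delta_w,\qquad EE'E=d^{-3}E.
\end{equation}

The operator $E$ is not yet the test for zero that we want, because other irreducible representations also have $L$-fixed vectors. The next lemma gives us enough control over them. Here $\mu$ is the M\"obius function.

\begin{lem}\label{l:spherical}
Let $V$ be an irreducible representation of $H$ with $V^L\neq0$, on which $z$ acts by a root of unity $\zeta$ of order $d$. There is an integer $m\ge1$ with the following properties.
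\begin{enumerate}[(i)]
\item If $m=1$ then $V\simeq S_\zeta$. If $m>1$ then $V^{L'}=0$.
\item Let $J$ be the number of elements of order $m$ in $(\Q/\Z)^3$. For every $k\in\Z$,
\[
Ex^kE=\Big(\frac1J\sum_{m'\mid m,\ dm'\mid k}\mu(m/m')\,m'^{\,3}\Big)E.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Decompose $V=\bigoplus_\theta V_\theta$, where $\theta\in(\Q/\Z)^3$ and $t_b$ acts on $V_\theta$ by $e^{2\pi i\theta b}$. The group $L$ permutes the summands. By \eqref{e:commutator} the $y_a$ act on the indices by all translations by elements of $d^{-1}\Z^3/\Z^3$. The group $\SL_3(\Z)$ acts linearly, and it is transitive on the elements of $(\Q/\Z)^3$ of any given order. So the $L$-orbits are the sets
\[
\Theta_m=\{\theta: d\theta\text{ has order }m\},\qquad |\Theta_m|=d^3J.
\]
As $V$ is irreducible, the indices which occur form a single orbit $\Theta_m$.

If $m>1$ then $0\notin\Theta_m$, so $V^{L'}=0$. If $m=1$ then $t_b$ acts trivially for $b\in d\Z^3$. These elements generate $H_d$ together with $L$ and $z$, so $H_d$ acts on $V^L$ by the character $\zeta^c$. Frobenius reciprocity gives $V\simeq S_\zeta$. This proves (i).

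The components $w_\theta$ of a vector $w\in V^L$ are permuted transitively by $L$, so they have the same norm. Hence
\[
\langle x^kw,w\rangle=\frac{\|w\|^2}{|\Theta_m|}\sum_{\theta\in\Theta_m}e^{2\pi ik\theta_1}.
\]
The characteristic function of $\Theta_m$ is the sum, over $m'\mid m$, of $\mu(m/m')$ times that of the subgroup $\{dm'\theta=0\}$. The sum of $e^{2\pi ik\theta_1}$ over this subgroup is $(dm')^3$ if $dm'\mid k$ and zero otherwise. An operator on the complex Hilbert space $V^L$ is determined by its quadratic form, so (ii) follows.
\end{proof}

\subsection{The test for zero}

By Lemma \ref{l:spherical}.(i) the operator $EE'E$ vanishes on every irreducible representation other than the $S_\zeta$. It remains to cancel the factor $d^{-3}$ in \eqref{e:EE}.

\begin{prop}\label{p:zero-test}
There is a definable operator $P$ for $H$ which is the orthogonal projection onto $\C\delta_0$ on each $S_\zeta$, and is zero on every other irreducible representation.
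\end{prop}

\begin{proof}
Since $x$ is unitary, $4-x$ is invertible in every representation. So the operators
\[
F_1:=Ex(4-x)^{-1}E=\sum_{k\ge1}4^{-k}Ex^kE,\qquad F_2:=4Ex(4-x)^{-2}E=\sum_{k\ge1}k4^{-k}Ex^kE
\]
are definable. We claim that $W:=F_1+F_1^2+1-E$ is invertible on every irreducible $V$.

On $\ker E$ it is the identity. Suppose that $V^L\ne0$. By Lemma \ref{l:spherical}.(ii), $F_1$ acts on $V^L$ by the scalar
\[
f=\frac1J\sum_{m'\mid m}\frac{\mu(m/m')\,m'^{\,3}}{4^{dm'}-1}.
\]
By Zsigmondy's theorem \cite{Zsi}, which has no exceptional case for the base $4$, there is a prime $\ell$ modulo which $4$ has order exactly $dm$. Then $dm\mid\ell-1$, so $\ell\nmid m$. The term $m'=m$ of the sum therefore has negative $\ell$-adic valuation, while the other terms are $\ell$-integral. Hence $f\neq0$. Also $|f|\le\sum_{k\ge1}4^{-k}=1/3$. So $f+f^2\ne0$, which proves the claim.

Thus $D:=F_2W^{-1}$ is definable. On $S_\zeta$ we have
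\[
F_1=\frac{1}{4^d-1}E,\qquad F_2=\frac{d\,4^d}{(4^d-1)^2}E=d\,(F_1+F_1^2),
\]
so $D=dE$. Put $P:=EE'ED^3$. It equals $E$ on $S_\zeta$ by \eqref{e:EE}. On any other irreducible representation, one of $E$ and $E'$ is zero.
\end{proof}

\subsection{Loops}

With $P$ in hand, a copy of $H$ can serve as a clock which repeats an operation exactly $d$ times.

\begin{lem}\label{l:loop}
Let $B$ be a bounded definable square matrix of operators for a group $\Gamma'$. There are a rational number $\lambda>0$ and a bounded definable matrix $\Phi(B)$ for $\Gamma'\times H$ with the following property. For every representation $V'$ of $\Gamma'$ and every $\zeta$ of order $d$,
\[
\Phi(B)=\lambda^dB^d\otimes P\qquad\text{on }V'\otimes S_\zeta.
\]
\end{lem}

\begin{proof}
Choose $\lambda$ with $\lambda\|B_{V'}\|\le1/2$ for all $V'$. Put $U:=\lambda B\otimes x$ and
\[
\Phi(B):=PU\big(1-(1-P)U\big)^{-1}P=\sum_{k\ge0}(\lambda B)^{k+1}\otimes Px\big((1-P)x\big)^kP.
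\]
In every representation $P$ is an orthogonal projection. So the inverse exists and $\|\Phi(B)\|\le1$. In $S_\zeta$ the vector $((1-P)x)^k\delta_0$ equals $\delta_{(k,0,0)}$ for $0\le k<d$ and vanishes for $k\ge d$. After applying $Px$, only the term $k=d-1$ survives.
\end{proof}

\section{Simulation of counter machines}\label{s:machines}

The goal of this section is to realize a nullity function by a definable operator for a power of $H$.

\subsection{Counters modulo $d$}

\begin{defn}
A \textbf{counter machine} with $t\ge1$ counters is a finite set $Q$ of states together with a rule. The rule assigns to each $q\in Q$ and each $Z\subset\{1,\dots,t\}$ a state $q'$ and a vector $\epsilon\in\{-1,0,1\}^t$. For $d\ge2$, a \textbf{configuration modulo $d$} is a pair $(q,u)\in Q\times(\Z/d)^t$. Its successor is $(q',u+\epsilon)$, where $(q',\epsilon)$ is assigned to $q$ and $Z=\{k:u_k=0\}$. A state $q$ is \textbf{halting} if it is assigned $(q,0)$ for every $Z$.

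Let $(A_d)$ be a logspace family with $s+s'\le t$. The machine \textbf{computes} $(A_d)$ if it has a state $q_{\mathrm{in}}$, and distinct halting states $q_\alpha$ indexed by the possible entries $\alpha$, with the following property. For all $d\ge2$ and all $i,j$, the configuration $(q_{\mathrm{in}},(i,j,0))$ leads to $(q_\alpha,(i,j,0))$ with $\alpha=A_d(i,j)$.
\end{defn}

No configuration can repeat before the machine halts, so such a computation takes at most $|Q|d^t$ steps. The next lemma is the classical simulation of tapes by counters (\cite[Ch.~14]{Min}, \cite{FMR}). We recall the argument because our counters are cyclic.

\begin{lem}\label{l:counter}
Every logspace family is computed by a counter machine.
\end{lem}

\begin{proof}
A block of $c$ counters holds an integer in $[0,d^c)$, written in base $d$. Call such a block a register. A register can be tested for zero, increased by one and decreased by one, since carries are detected by testing digits for zero. With spare registers one can then copy a register, multiply it by a constant, and divide it by a constant while keeping the remainder in the state.

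The coordinates of $i$ and $j$ can be copied into registers and then restored. The integer $d$ is obtained by counting the steps in which a spare counter returns to zero. Repeated division by $2$ yields the binary digits of all these numbers.

Consider a one-tape Turing machine as in Definition \ref{d:nullity}, with $\beta$ tape symbols. Encode the parts of the tape to the left and to the right of the head as two integers in base $\beta$. Since $O(\log d)$ cells are used, there is a constant $c\ge2$ such that these integers are less than $d^c$ for all $d\ge2$. One move of the head amounts to a multiplication by $\beta$, the addition of a digit, and a division by $\beta$. So the counter machine can write the input on the simulated tape and follow the computation. At the end it stores the answer in its state and resets all counters other than the first $s+s'$.
\end{proof}

\subsection{The linear system attached to a machine}

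\begin{prop}\label{p:simulation}
Let $(A_d)$ be a logspace family computed by a machine with $t$ counters, and put $r=2t$. There is a definable operator $T$ for $H^r$ such that for every irreducible representation $V$ of $H^r$,
\[
\dim\ker T_V=\begin{cases}\dim\ker A_d&\text{if }V\simeq S_\zeta^{\otimes r}\text{ with $\zeta$ of order }d\ge2,\\0&\text{otherwise.}\end{cases}
\]
A system of equations defining $T$ can be computed from the machine.
\end{prop}

\begin{proof}
The first $t$ factors of $H^r$ will be the counters and the last $t$ will be clocks. We write $x_k$, $z_k$, $P_k$ and $E'_k$ for the operators attached to the $k$-th factor. We write $\Phi_k$ for the construction of Lemma \ref{l:loop} with the $k$-th factor as clock.

Define a $Q\times Q$ matrix $B$ by
\[
B_{q',q}:=\sum_Z\ \prod_{k\le t}x_k^{\epsilon_k}\prod_{k\in Z}P_k\prod_{k\le t,\ k\notin Z}(1-P_k).
\]
The sum is over those $Z$ for which the rule assigns to $(q,Z)$ the state $q'$, and $\epsilon$ is the accompanying vector. The matrix $B$ is definable and bounded. For $u\in(\Z/d)^t$ put
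\[
[u]:=\delta_{(u_1,0,0)}\otimes\cdots\otimes\delta_{(u_t,0,0)}\in S_\zeta^{\otimes t}.
\]
Represent a configuration $(q,u)$ by the vector $[u]$ placed in the coordinate $q$. Then $B$ sends each configuration to its successor. Let
\[
\Psi:=\Phi_{2t}(\cdots\Phi_{t+1}(B^{|Q|})\cdots),\qquad G:=\sum_\alpha\alpha\,\Psi_{q_\alpha,q_{\mathrm{in}}}.
\]
On $S_\zeta^{\otimes r}$ we have $\Psi=c_d\,B^{|Q|d^t}\otimes P^{\otimes t}$ for some $c_d>0$. The machine has halted after $|Q|d^t$ steps. Writing $[i,j]:=[(i,j,0)]\otimes\delta_0^{\otimes t}$, we therefore obtain
\begin{equation}\label{e:G}
G[i,j]=c_d\,A_d(i,j)\,[i,j].
\end{equation}

We need one more operator for each $k\le s+s'$. Put
\[
B_k:=\begin{pmatrix}x_k&P_kx_k\\0&x_k\end{pmatrix},\qquad R_k:=\begin{pmatrix}1&-1\end{pmatrix}\Phi_r(B_k)\begin{pmatrix}0\\1\end{pmatrix}.
\]
The upper right entry of $B_k^d$ is $\sum_{l=0}^{d-1}x_k^lP_kx_k^{d-l}$. So whenever the last tensor factor is $S_\zeta$ with $\zeta$ of order $d$, the operator $R_k$ is a positive multiple of
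\begin{equation}\label{e:R}
\Big(\sum_{l=0}^{d-1}x_k^lP_kx_k^{-l}-1\Big)x_k^dP_r.
\end{equation}

Let $T$ be the column of operators which expresses the following conditions on a vector $v\in V$.
\begin{enumerate}[(a)]
\item $P_kv=v$ for $s+s'<k\le r$.
\item $z_kv=z_rv$ for all $k$.
\item $P_rx_rv=0$.
\item $R_kv=0$ for $k\le s+s'$.
\item $x_kv=v$ for $k\le s$.
\item $E'_{s+1}\cdots E'_{s+s'}\,Gv=0$.
\end{enumerate}

Let $V=V_1\otimes\cdots\otimes V_r$ be irreducible, and suppose that there is a solution $v\ne0$. By (a), $V_k$ is a Schr\"odinger representation for $k>s+s'$. By (b), all the $V_k$ have the same central character $\zeta$, say of order $d$. If $d=1$ then $P_rx_rv=v$, contradicting (c). So $d\ge2$. If $V_k$ were not a Schr\"odinger representation for some $k\le s+s'$, then $P_k=0$, and (d) would give $x_k^dv=0$ by \eqref{e:R}. This is impossible. Hence $V\simeq S_\zeta^{\otimes r}$.

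Now let $V=S_\zeta^{\otimes r}$ with $d\ge2$. Condition (b) holds automatically, and (c) follows from (a). In \eqref{e:R} we have $x_k^d=1$, and the sum is the projection onto the span of the $\delta_{(l,0,0)}$ in the $k$-th factor. So (a) and (d) say exactly that
\[
v=\sum_{i\in(\Z/d)^s}\ \sum_{j\in(\Z/d)^{s'}}f(i,j)\,[i,j]
\]
for some function $f$. Condition (e) says that $f(i,j)=f(j)$ does not depend on $i$. By \eqref{e:EE}, the vector $E'_{s+1}\cdots E'_{s+s'}[i,j]$ does not depend on $j$, and these vectors are linearly independent as $i$ varies. In view of \eqref{e:G}, condition (f) says that $\sum_jA_d(i,j)f(j)=0$ for every $i$. Thus $\ker T_V\simeq\ker A_d$.

Systems defining $P$ and $E'$ are fixed once and for all. A bound for the norm of $B$ can be read off from the rule of the machine, and each $\Phi_k$ has norm at most $1$. So the constants $\lambda$ can be computed. The remaining steps are the explicit ones of Lemma \ref{l:closure}.
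\end{proof}

\section{Betti numbers in congruence towers}\label{s:betti}

We first show that every congruence tower gives nullity functions. We then prove the converse and draw its consequences.

\subsection{Betti numbers are nullity functions}

\begin{prop}\label{p:upper}
Let $X$ be a finite connected complex and $\rho:\pi_1(X)\to\GL_n(\Z)$ a homomorphism. For each $j$, the functions $N\mapsto b_j(X_N)$ and $N\mapsto b_j^{\new}(X_N)$ on $\Z_{\ge2}$ are nullity functions.
\end{prop}

\begin{proof}
Let $G_N$ be the image of $\pi_1(X)$ in $\GL_n(\Z/N)$, and let $m$ be the number of $j$-cells of $X$. A cellular $j$-cochain on $X_N$ is a function
\[
f:\mathrm{Mat}_n(\Z/N)\times\{1,\dots,m\}\to\C
\]
which vanishes outside $G_N$. The cohomology is the space of harmonic cochains, that is, the kernel of the combinatorial Laplacian. The Laplacian is given by a matrix over $\Z[\pi_1(X)]$ which does not depend on $N$. Summation over the fibres of $G_N\to G_{N'}$ is adjoint to pullback and preserves harmonic cochains. So $b_j^{\new}(X_N)$ is the dimension of the space of harmonic cochains whose fibre sums vanish for every proper divisor $N'$ of $N$.

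In both cases we have a system of $N^{O(1)}$ linear equations in $N^{O(1)}$ unknowns, with integer coefficients bounded independently of $N$. Each coefficient can be computed in space $O(\log N)$ by matrix arithmetic modulo $N$, provided that membership in $G_N$ can be tested in that space. Now $G_N$ is the connected component of the identity in the undirected graph on $\mathrm{Mat}_n(\Z/N)$ defined by multiplication by a fixed symmetric generating set. This graph has $N^{n^2}$ vertices. Reingold's theorem \cite{Rei} states that connectivity between two vertices of an undirected graph is decidable in space logarithmic in its size, which gives the required test.

To match the indexing in Definition \ref{d:nullity}, add further unknowns together with equations setting them to zero, and then add zero rows.
\end{proof}

\subsection{Realization of nullity functions}

We embed $H^r$ block diagonally in $\SL_{5r}(\Z)$, so that $H^r(N)=H(N)^r$.

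\begin{thm}\label{t:realize}
Let $\nu$ be a nullity function. There exist $r\ge1$, a closed hyperbolic $3$-manifold $M$ with $b_1(M)=0$, and a surjection $\rho:\pi_1(M)\to H^r$ such that for all $N\ge2$,
\[
b_1^{\new}(M_N)=\varphi(N)N^{3r}\nu(N),\qquad b_1(M_N)=\sum_{d\mid N,\ d>1}\varphi(d)\,d^{3r}\nu(d).
\]
\end{thm}

\begin{rem}\label{r:weight}
Suppose that the image $\Gamma$ of $\rho$ is $H^r$ or $\SL_n(\Z)$, so that $\Gamma(N)\Gamma(N')=\Gamma(\gcd(N,N'))$. Then $b_j^{\new}(X_N)$ takes each positive value only finitely often, and so a weight is necessary. Indeed the new cohomology is a representation of $\Gamma$ defined over $\Q$. If its dimension is bounded, then its image has bounded order by Minkowski's theorem, and only finitely many kernels can occur. If two nonzero new spaces of levels $N$ and $N'$ have the same kernel, then both are trivial on $\Gamma(\gcd(N,N'))$. This forces $N=N'$.
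\end{rem}

\begin{proof}
Take $T$ from Lemma \ref{l:counter} and Proposition \ref{p:simulation}. By Lemma \ref{l:FAb} we may apply Corollary \ref{c:realize} to $H^r$. For each $d\ge2$ there are $\varphi(d)$ pairwise non-isomorphic representations $S_\zeta^{\otimes r}$ with $\zeta$ of order $d$. Each has dimension $d^{3r}$ and is trivial on $H^r(N)$ exactly when $d\mid N$. On each of them $\dim\ker T=\nu(d)$, and no other irreducible representation contributes.
\end{proof}

This completes the proof of Theorem \ref{t:intro-main}.

\begin{ex}
Fix a prime $p$. Let $K$ be a set of positive integers such that membership of $k$ is decidable in space $O(k)$. The characteristic function of $\{p^k:k\in K\}$ is a nullity function. We obtain a $p$-adic analytic tower of hyperbolic $3$-manifolds in which $b_1(M_{p^k})>b_1(M_{p^{k-1}})$ exactly when $k\in K$.
\end{ex}

\subsection{The case of special linear groups}\label{sub:SLn}

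\begin{prop}\label{p:SLn}
Let $\nu$ be the nullity function of a family computed by a machine with $t$ counters. Put $r=2t$ and $n=5r$. From the machine one can compute a closed hyperbolic $3$-manifold $M$ and a surjection $\rho:\pi_1(M)\to\SL_n(\Z)$ such that for all $N\ge1$,
\[
b_1(M_N)=\frac{|\SL_n(\Z/N)|}{N^{7r}\,|\SL_3(\Z/N)|^r}\sum_{d\mid N,\ d>1}\varphi(d)\,d^{3r}\nu(d).
\]
\end{prop}

\begin{proof}
Regard the operator $T$ of Proposition \ref{p:simulation} as a definable operator for $\SL_n(\Z)$, and apply Corollary \ref{c:realize} to this group. The restriction of $\C[\SL_n(\Z/N)]$ to $H^r$ is a multiple of the regular representation of $H^r/H^r(N)$. The multiplicity is the index of that group in $\SL_n(\Z/N)$, which is the fraction in the statement. The sum is the dimension of $\ker T$ on one copy, as in the proof of Theorem \ref{t:realize}. The constructions of Proposition \ref{p:simulation}, Lemma \ref{l:group} and Proposition \ref{p:surgery} are all effective.
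\end{proof}

\begin{proof}[Proof of Theorem \ref{t:intro-primes}]
Clearly (iii) implies (ii), and (ii) implies (i) by Proposition \ref{p:upper}. In Proposition \ref{p:SLn}, $b_1(M_p)$ is a positive multiple of $\nu(p)$ for every prime $p$. Together with Lemma \ref{l:counter}, this shows that (i) implies (iii).
\end{proof}

\subsection{Undecidability}\label{sub:undecidable}

\begin{proof}[Proof of Theorem \ref{t:intro-undecidable}]
Consider programs with two counters taking values in $\Z_{\ge0}$, whose instructions increase a counter by one, decrease a positive counter by one, or test a counter for zero. By Minsky's theorem (\cite[Ch.~14]{Min}), no algorithm decides whether such a program halts when started with both counters equal to zero.

Given a program, let $A_d$ be the $1\times1$ matrix whose entry is $0$ if the program halts within $d-1$ steps, and $1$ otherwise. This is a logspace family with $s=s'=0$. It is computed by the following machine with three counters modulo $d$. While the program has not halted, the machine increases the third counter. If that counter has returned to zero, it stops the simulation; otherwise it performs one step of the program on the first two counters. At most $d-1$ steps are performed, so the first two counters never wrap around. When the simulation ends, the machine remembers the reason, clears the counters and enters the corresponding halting state.

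Apply Proposition \ref{p:SLn} with $t=3$, so that $n=30$. If the program does not halt, then $\nu=0$ and $b_1(M_N)=0$ for all $N$. If it halts, then $\nu(N)=1$, and hence $b_1(M_N)>0$, for all sufficiently large $N$. So an algorithm deciding whether $b_1(M_N)$ vanishes for all $N$ in any fixed infinite set would decide the halting problem.
\end{proof}

\subsection{Concluding remarks}

Theorem \ref{t:intro-main} describes all congruence towers taken together, and the group in part (ii) grows with the memory needed to compute $\nu$. We have not determined which functions occur for a fixed group. Nor do we know the least $n$ for which Theorem \ref{t:intro-undecidable} holds with $\SL_n(\Z)$. The value $30$ comes from a direct count, and the method does not apply to $\SL_2(\Z)$, which has no infinite FAb subgroup. Finally, it would be interesting to know whether similar behaviour occurs when $X$ is aspherical and $\rho$ is injective.

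\end{document}
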